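\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\bc}{\mathbf c}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\bB}{\mathbf B}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\title{Unique recovery of piecewise smooth transversely isotropic media\\ with unknown axis from the elastic-wave Dirichlet-to-Neumann map}
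\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the local dynamical Dirichlet-to-Neumann map determines the density, the five moduli, the symmetry axis and the interfaces of a piecewise smooth transversely isotropic medium. The moduli are subject to pointwise inequalities, which cover the usual case of positive anellipticity. No analyticity and no condition on the rays is assumed, and the two shear speeds may cross or touch. The medium is recovered at every point joined to the measurement surface by a broken line of the axis field, as soon as the observation time exceeds the two-way shear travel time along that line. This time cannot be shortened in general.
\end{abstract}

\section{Introduction}

We investigate the determination of a transversely isotropic (TI) elastic body from waves that are excited and recorded on a part of its surface. The parameters are only piecewise smooth, and the symmetry axis and the interfaces are among the unknowns. Media of this type, with an axis whose tilt varies from point to point, are the standard anisotropic model in seismology \cite{Th,dHUV}.

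Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary, and let $\Sigma\subset\partial\Omega$ be open. The displacement $u$ solves
\begin{equation}\label{wave}
\begin{cases}
\rho\,\partial_t^2u=\dv(\bC\varepsilon(u))&\text{in }\Omega\times(0,T),\\
u=f&\text{on }\partial\Omega\times(0,T),\\
u=\partial_tu=0&\text{at }t=0,
\end{cases}
\end{equation}
where $\varepsilon(u)$ is the symmetric part of $\nabla u$. The density $\rho$ is bounded and uniformly positive. The stiffness tensor $\bC=(C^{ijkl})$ is bounded, has the usual symmetries, and is uniformly positive on symmetric matrices. The data are the local Dirichlet-to-Neumann map (DN map)
\[
\Lambda_T^\Sigma:\ C_c^\infty(\Sigma\times(0,T))\ni f\mapsto(\bC\varepsilon(u))\nu|_{\Sigma\times(0,T)},
\]
where $\nu$ is the unit normal and the traction is taken in the weak sense.

For isotropic media, interior uniqueness was first obtained under conditions on the rays \cite{Ra}, and later also in the presence of interfaces \cite{SUV,BdHKU}. Results for smooth isotropic media without such conditions have appeared very recently \cite{OAI1,DD,DDDZ}.

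For anisotropic media, de Hoop, Nakamura and Zhai \cite{dHNZ} proved uniqueness of piecewise \emph{analytic} TI media with a \emph{known} axis. They also treated analytic orthorhombic media and piecewise constant ones; for the latter see also \cite{CNO}. Their interior argument is analytic continuation from the boundary, and they point out that less regular parameters call for another method. For generic smooth media, the boundary values were determined in \cite{ISSW}.

Smooth TI media have been studied through travel times by Mazzucato and Rachele \cite{MR}, de Hoop, Uhlmann and Vasy \cite{dHUV}, and Zou \cite{Z1,Z2}. Under convexity or related geometric hypotheses, these works recover some of the parameters when the others are known or suitably related. They leave open the simultaneous recovery of all parameters, which is the subject of this paper.

A TI medium is described by $\rho$, a unit vector $\bn$ defined up to sign, and five moduli. In an orthonormal frame with third vector $\bn$ we write
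\[
(c_{11},c_{33},c_{13},c_{44},c_{66})=\rho^{-1}(C^{1111},C^{3333},C^{1133},C^{1313},C^{1212}),\qquad c_*=c_{13}+c_{44}.
\]
We use the following three notions.
\begin{enumerate}
\item The parameters are \emph{admissible} if $\bC$ is positive on symmetric matrices and
\begin{gather}
0<c_*^2<\min\{c_{11}(c_{33}-c_{44}),\ c_{33}(c_{11}-c_{44})\},\label{adm1}\\
c_*^2\ne(c_{11}-c_{44})(c_{33}-c_{44}),\qquad |c_*|\ne\sqrt{c_{11}c_{33}}-c_{44}.\label{adm2}
\end{gather}
Both lines follow from
\begin{equation}\label{anell}
c_{33}>c_{44},\qquad 0<c_*^2<(c_{11}-c_{44})(c_{33}-c_{44}).
\end{equation}
The last inequality says that the anellipticity is positive, which is typical of shales and of finely layered rocks \cite{Th,Ber}.

\item The medium is \emph{piecewise smooth and admissible} if there are closed sets $\Gamma'\subset\Gamma\subset\overline\Omega$, with $\partial\Omega\subset\Gamma$ and $\Gamma'$ of two-dimensional Hausdorff measure zero, such that the following holds. Off $\Gamma$, the parameters are smooth and admissible. Near each point of $\Gamma\setminus\Gamma'$, the set $\Gamma$ is a smooth surface, and on each side of it within $\Omega$ the parameters are restrictions of smooth admissible ones.

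\item An \emph{axis path} is a continuous curve that starts on $\Sigma$, then stays in $\Omega$, avoids $\Gamma'$ and ends off $\Gamma$. It is made of finitely many integral curves of $\pm\bn$, which are transversal to $\Gamma$ where they meet it and are joined where the path crosses $\Gamma$. Its \emph{travel time} is $\int c_{44}^{-1/2}\,ds$. We let $\Omega(T)$ be the open set of endpoints of axis paths with travel time less than $T/2$.
\end{enumerate}
The main result, Theorem~\ref{main}, is as follows.
\begin{quote}
\emph{If two piecewise smooth admissible media have the same map $\Lambda_T^\Sigma$, then their densities and stiffness tensors agree almost everywhere in the set $\Omega(T)$ of either medium.}
\end{quote}
In particular, the two media have the same axis and the same discontinuities there. Corollary~\ref{global} gives global uniqueness when the axis is transversal to a foliation, as it is in vertical, tilted and radial TI models. Remark~\ref{sharp} shows that the time is optimal.

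Rays may be trapped, and the qSV wave front may have cusps in oblique directions. The characteristics have variable multiplicity. The two shear sheets always touch on the axis, and they may cross elsewhere. Since \eqref{adm1}--\eqref{adm2} do not involve $c_{66}$, the complex characteristic roots of the static operator may collide as well.

The proof starts as the boundary control method does \cite{Be}: the data give an operator $U$ that maps the waves of one medium to those of the other. With several wave speeds, domains of influence no longer identify $U$; compare \cite{BL}. We study instead the support of its Schwartz kernel. If $\delta$ is the size of the difference of the media near a point up to which they are known to agree, we show that the kernel is supported within $O(\delta)$ of the diagonal. So $U$ is a first-order differential operator up to an error $O(\delta^2)$. The algebra of the TI symbol then gives $\delta\le C\delta^{3/2}$, and hence $\delta=0$.

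Several ingredients have antecedents. Transferring solutions from one medium to the other is also the basis of \cite{LLS,OAI2}. The support analysis needs a Holmgren-type theorem for smooth TI media, Theorem~\ref{holm}. Its proof uses Tataru's Gaussian filter in time \cite{Tat} and H\"ormander's treatment of products of operators \cite{H59}. For the isotropic analogue see \cite{EINT}, and for earlier unique continuation results in TI media see \cite{LNS}. At interfaces we use concentrating solutions and the surface impedance tensor as in \cite{dHNZ,Tan}, and an irreducibility argument in the spirit of \cite{ISSW}.

We do not settle the problem for general smooth anisotropic media, nor for TI media that become isotropic or otherwise violate \eqref{adm1}--\eqref{adm2}. We also make no claim at points that no axis path reaches.

The plan is as follows. Section~\ref{transf} constructs $U$, and Section~\ref{ucp} establishes unique continuation and controllability. Section~\ref{kernel} locates the support of the kernel. In Section~\ref{recov} we recover the parameters, first at an interface and then in the interior. The calculations with the TI symbol are collected in Appendix~\ref{app}.

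\section{Transformation to an intertwining relation}\label{transf}

Let $(\rho_j,\bC_j)$, $j=1,2$, be two piecewise smooth admissible media with the same map $\Lambda_T^\Sigma$. Axis paths and the sets $\Omega(\cdot)$ will refer to the first one. We attach to $\Omega$ a thin exterior collar $D_0$ over $\Sigma$ and put $\tilde\Omega=\Omega\cup\Sigma\cup D_0$. In both cases we fill $D_0$ with one fixed homogeneous medium. The operator
\[
A_j=-\rho_j^{-1}\dv\big(\bC_j\varepsilon(\cdot)\big),
\]
with form domain $H_0^1(\tilde\Omega)$, is positive and self-adjoint in $L^2(\tilde\Omega,\rho_j\,dx)$. Let $\cC_j(t)=\cos(t\sqrt{A_j})$. Let $\cH_r$ be the closed span of the functions $\cC_1(t)f$ with $f\in L^2(D_0)$ and $|t|<r$.

\begin{lemma}\label{defU}
There is a contraction $U:L^2(\tilde\Omega,\rho_1dx)\to L^2(\tilde\Omega,\rho_2dx)$ such that $Uf=f$ for $f\in L^2(D_0)$ and
\begin{equation}\label{inter}
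U\cC_1(t)v=\cC_2(t)Uv\qquad\text{for }v\in\cH_r,\quad r+|t|<T/2.
\end{equation}
\end{lemma}

\begin{proof}
Consider the wave generated in the first medium by a source in $C_c^\infty(D_0\times(0,T))$. At each time its trace on $\partial\Omega$ is an $H^{1/2}$ limit of functions in $C_c^\infty(\Sigma)$. Replace this wave inside $\Omega$ by the wave of the second medium with the same trace. The traction on $\Sigma$ does not change, so the result is the wave generated by the same source in the second medium. The two waves therefore agree in $D_0\times(0,T)$, and Duhamel's formula gives
\[
(\cC_1(t)f,g)=(\cC_2(t)f,g),\qquad f,g\in L^2(D_0),\quad|t|<T.
\]
Since $2\cC_j(t)\cC_j(t')=\cC_j(t+t')+\cC_j(t-t')$, the assignment $\cC_1(t)f\mapsto\cC_2(t)f$, $|t|<T/2$, extends to an isometry on $\cH_{T/2}$. We let $U$ be this isometry, extended by zero on the orthogonal complement. The same product formula gives \eqref{inter}.
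\end{proof}

Let $O$ be the open set of points having a neighborhood $V$ such that the media agree almost everywhere in $V$ and $Uv=v$ for all $v\in L^2(V)$. It contains $D_0$. A contraction that fixes a vector and preserves its norm has an adjoint that fixes it too. Therefore
\begin{equation}\label{onO}
Uv=v\ \text{ for }v\in L^2(O),\qquad (Uv)|_O=v|_O\ \text{ for all }v.
\end{equation}
Our aim is to show that $O$ is dense in $\Omega(T)$.

\section{Unique continuation along the symmetry axis}\label{ucp}

Write $\bc=\bC/\rho$ and $v\odot\xi=\frac12(v\otimes\xi+\xi\otimes v)$. The principal symbol of $A$ is the matrix $a(x,\xi)$ given by $a(x,\xi)v=(\bc(v\odot\xi))\xi$. Its eigenvalues $\lambda_0,\lambda_-,\lambda_+$ belong to the SH, qSV and qP waves, and are described in Lemma~\ref{eig}. We introduce the closed conic set
\[
\cB=\{(x,\sigma,\xi):\ \sigma^2\in\Spec a(x,\xi)\ \text{ or }\ \sigma=\xi\cdot\bn(x)=0\}.
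\]
On $\cB$ we have $|\sigma|\le C|\xi|$. A covector is an \emph{exterior conormal} of a closed set at one of its points if it is the differential there of a smooth function whose restriction to the set has a local maximum at that point. Subtracting a quadratic term, we can always make the maximum strict.

\begin{theorem}\label{holm}
Let the medium be smooth and admissible in an open set. Let $u(t,x,y)$ be a distribution, possibly depending on parameters $y\in\R^k$, that solves $(\partial_t^2+A)u=0$ in the variables $(t,x)$. If $(\sigma,\xi,\eta)$ is an exterior conormal of $\supp u$ at $(t,x,y)$, then $(x,\sigma,\xi)\in\cB$.
\end{theorem}

\begin{proof}
\emph{Step 1: reductions.} Let $\psi$ have a strict maximum on $\supp u$ at the given point. Mollifications $u_n$ of $u$ in $(t,y)$ are smooth, because $A$ is elliptic and $A^lu_n=(-\partial_t^2)^lu_n$. Choose $(t_n,x_n,y_n)$ tending to the given point with $u_n(t_n,x_n,y_n)\neq0$. The maximum points of $\psi(\cdot,\cdot,y_n)$ on $\supp u_n(\cdot,\cdot,y_n)$, within a small closed ball, converge to $(t,x)$. Since $\cB$ is closed, it suffices to treat smooth solutions without parameters.

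Put $X=(t,x)$, take the point to be $X=0$, and denote the conormal by $N=(\sigma,\theta)$. Then $\supp u\subset\{N\cdot X\le M|X|^2\}$ near $0$ for some $M>0$. We assume $(0,N)\notin\cB$ and show that $u=0$ near $0$.

Write $\Xi=(\omega,\xi)$. We have $\det(a-\omega^2)=p_1p_2$, where
\[
p_1=\lambda_0-\omega^2,\qquad p_2=(\lambda_+-\omega^2)(\lambda_--\omega^2)
\]
are polynomials in $\Xi$ with smooth coefficients, of degrees $m_1=2$ and $m_2=4$. Apply to the equation a differential operator whose symbol is the adjugate of $a-\omega^2$. This gives
\[
Pu:=(P_1P_2+P')u=0.
\]
Here $P_j$ is a scalar operator with symbol $p_j$, $P'$ is a matrix operator of order five, and no coefficient depends on $t$. By Lemma~\ref{roots} there are $\omega_0$ and $l>|\sigma|$, with $\omega_0=0$ if and only if $\sigma=0$, such that at $x=0$
\begin{equation}\label{simple}
\Xi\in\R^4,\quad|\omega-\omega_0|\le l,\quad p_j(\Xi+iN)=0\quad\Longrightarrow\quad N\cdot\nabla_\Xi p_j(\Xi+iN)\ne0 .
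\end{equation}
Common zeros of $p_1$ and $p_2$ are not excluded.

\emph{Step 2: a Carleman estimate.} Fix $|\sigma|<l_1<l_2<l$ and $\beta\in C_c^\infty(\omega_0-l,\omega_0+l)$ with $\beta=1$ on $[\omega_0-l_2,\omega_0+l_2]$. For a large number $\mu$, set
\[
\phi=N\cdot X+\tfrac\mu2(N\cdot X)^2-(M+2)|X|^2 .
\]
Then $\phi\le-|X|^2$ on $\supp u$ near $0$. The operator $P_{j,\phi}=e^{\phi/h}h^{m_j}P_je^{-\phi/h}$ has the semiclassical principal symbol $q_j=p_j(x,\Xi+i\nabla\phi)$.

At $X=0$, the zeros of $q_j$ with $\omega\in\supp\beta$ form a compact set, since $p_j$ is elliptic in $\xi$. On this set
\[
\{\operatorname{Re}q_j,\operatorname{Im}q_j\}\ge\mu|N\cdot\nabla_\Xi p_j|^2-C,
\]
with $C$ independent of $\mu$. By \eqref{simple}, there is $c>0$ such that for every large $\mu$ we can find $K$ with
\[
K|q_j|^2+K(1-\beta(\omega))^2\langle\Xi\rangle^{2m_j}+\{\operatorname{Re}q_j,\operatorname{Im}q_j\}\ge c\mu\langle\Xi\rangle^{2m_j}
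\]
for $X$ near $0$. Let $\|\cdot\|_k$ denote the semiclassical Sobolev norm. Split $P_{j,\phi}$ into its symmetric and antisymmetric parts and use G\aa rding's inequality \cite[Chapter 4]{Zw}. For small $h$ and for $v$ supported near $0$, we obtain
\[
c'\sqrt{\mu h}\,\|v\|_{k+m_j}\le\|P_{j,\phi}v\|_k+C_\mu\sqrt h\,\|(1-\beta(hD_t))v\|_{k+m_j},\qquad k=0,2,
\]
with $c'$ independent of $\mu$. The case $k=2$ follows from the case $k=0$ applied to derivatives of $v$, because commutators contribute only $O(h)$.

We apply this estimate with $j=1$, $k=0$ to $P_{2,\phi}v$, and with $j=2$, $k=2$ to $v$. Commuting $\beta(hD_t)$ with $P_{2,\phi}$ costs only $O(h^{3/2})\|v\|_6$. Hence
\[
\tfrac12c'^2\mu h\|v\|_6\le\|P_{1,\phi}P_{2,\phi}v\|_0+C_\mu\|(1-\beta(hD_t))v\|_6 .
\]
The contribution of $P'$ is at most $Ch\|v\|_6$. Here $C$ is independent of $\mu$, provided that $h$ is small and $|\nabla\phi|\le2|N|$ on $\supp v$. We fix $\mu$ so large that this term is absorbed. With $P_\phi=e^{\phi/h}h^6Pe^{-\phi/h}$, we arrive at
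\begin{equation}\label{carl}
h\|v\|_6\le C\|P_\phi v\|_0+C\|(1-\beta(hD_t))v\|_6,\qquad v\in C_c^\infty(|X|<5r).
\end{equation}
We take $r$ so small that, in addition, $|\partial_t\phi|\le l_1$ on this ball and $\phi\le-|X|^2$ on its intersection with $\supp u$.

\emph{Step 3: filtering in time.} Let $\chi\in C_c^\infty(|X|<2r)$ equal $1$ for $|X|\le r$. For $|\omega-\omega_0|<(l_2-l_1)/2$ and a small $\kappa>0$, put
\[
w(t,x)=\int e^{[i\omega(t-t')-(t-t')^2/2\kappa]/h}(\chi u)(t',x)\,dt',\qquad v=e^{\phi/h}w .
\]
Since $\phi$ is quadratic,
\[
\tilde\phi(t',x):=\max_t\Big\{\phi(t,x)-\frac{(t-t')^2}{2\kappa}\Big\}=\Big(\phi+\frac{\tilde\kappa}2(\partial_t\phi)^2\Big)(t',x),\qquad\frac1{\tilde\kappa}=\frac1\kappa-\partial_t^2\phi .
\]
For small $\kappa$ we have $\tilde\phi\le-r^2/2$ on $\supp[P,\chi]u$. The filter commutes with $P$, so $\|P_\phi v\|_0=O(e^{-c/h})$. For small $\kappa$, the function $v$ and its derivatives are also exponentially small in the region $|t|\ge3r$.

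The Fourier transform of $v$ in $t$, at the frequency $\omega'/h$, is bounded by
\[
C\int e^{[\tilde\phi(t',x)-\tilde\kappa(\omega'-\omega)^2/2]/h}\,|\chi u|\,dt',
\]
and similarly for its derivatives. On $\supp\chi u$ we have $\tilde\phi\le\tilde\kappa l_1^2/2$, while $|\omega'-\omega|\ge(l_1+l_2)/2$ wherever $\beta(\omega')\ne1$. Thus $\|(1-\beta(hD_t))v\|_6=O(e^{-c/h})$. We cut $v$ off in $3r<|t|<4r$ and use \eqref{carl}. As $\phi(0)=0$, it follows that
\begin{equation}\label{fbi}
|w(t,x)|\le Ce^{-c/h}\quad\text{uniformly for $(t,x)$ near $0$ and $\omega$ near $\omega_0$.}
\end{equation}

If $\sigma=0$, we take $\omega=0$. Then $(2\pi\kappa h)^{-1/2}w\to\chi u$, so $u=0$ near $0$.

If $\sigma\ne0$, then \eqref{fbi} is the FBI criterion for $(t,\omega_0)$ not to lie in the analytic wave front set of $u(\cdot,x)$; see \cite{Sj} or \cite[Chapter 3]{Ma}. This holds for all $t$ in an interval $I\ni0$ and all small $x$. At a boundary point of the support of a function of one variable, both directions belong to the analytic wave front set \cite[Theorem 8.5.6]{H1}. Since $\sigma\ne0$, the function $u(\cdot,x)$ vanishes on a subinterval of $I$ for small $x$. Hence it vanishes on all of $I$.
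\end{proof}

\begin{proposition}\label{control}
We have $L^2(D_0\cup\Omega(2r))\subset\cH_r$ for every $r>0$.
\end{proposition}

\begin{proof}
If $v\perp\cH_r$, then $u=\cC_1(t)v$ vanishes in $D_0$ for $|t|<r$. We must show that $v=u(0)$ vanishes in $\Omega(2r)$. After mollifying in time, at an arbitrarily small cost in $r$, we may assume that $u$ is smooth in $t$ with values in $H_0^1(\tilde\Omega)$. It suffices to prove that vanishing propagates along an axis path, with a loss of time arbitrarily close to the travel time.

First consider a segment of the path that avoids $\Gamma_1$. Choose coordinates in which $\partial_{x^3}=\sqrt{c_{44}}\,\bn$ and the segment is $\{x'=0,\ 0\le x^3\le b\}$. Suppose that $u=0$ near $[-r_1,r_1]\times\{0\}$, and let $r_2<r_1-b$. Take $b'>b$ close to $b$, a small $\epsilon>0$, and a smooth function $g$ with
\[
g(0)=0,\qquad g'>1,\qquad g(b)<r_1-r_2-\epsilon,\qquad g(b')\ge r_1 .
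\]
On the box $|t|\le r_1$, $|x'|\le\epsilon$, $0\le x^3\le b'$, consider
\[
\Psi=g(x^3)+r_1|x'|^2/\epsilon^2+\sqrt{t^2+\epsilon^2}.
\]
We have $u=0$ near the bottom of the box, and $\Psi\ge r_1$ on its other faces. If $\supp u$ met $\{\Psi<r_1\}$, then $\Psi$ would have an interior minimum on $\supp u$. There $-d\Psi=(\sigma,\xi)$ is an exterior conormal, and
\[
\sigma^2<1<c_{44}(\xi\cdot\bn)^2\le\min\Spec a(x,\xi)
\]
by Lemma~\ref{eig}. This contradicts Theorem~\ref{holm}. So $u=0$ near $[-r_2,r_2]\times\{(0,b)\}$.

Now consider a point where the path crosses $\Gamma_1$. The previous step, applied to the neighboring axis lines, shows that $u$ vanishes on the near side. At the initial point of the path this is true by assumption. Since $u$ is $H^1$ in space, it then solves the equation of a smooth extension of the medium on the far side. The normal $\nu$ of the interface satisfies $\nu\cdot\bn\ne0$, so Theorem~\ref{holm} shows that $u$ vanishes near the crossing point.
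\end{proof}

\section{The support of the intertwining kernel}\label{kernel}

Throughout this section we work in the following \emph{local setting}. We are given a ball $V$ with center $x_0$ and a smooth function $\varphi$ with $\varphi(x_0)=0$, whose gradient $\nu=\nabla\varphi(x_0)$ is a unit vector. Two smooth admissible media are given on $V$. They agree on $V_-=V\cap\{\varphi<0\}$, and $\nu\cdot\bn(x_0)\ne0$. Finally, $U$ is a bounded operator on $L^2(V)$ with
\begin{gather}
A_2Uv=UA_1v\quad\text{for }v\in C_c^\infty(V),\label{loc1}\\
Uv=v\ \text{ for }v\in L^2(V_-),\qquad(Uv)|_{V_-}=v|_{V_-}\ \text{ for all }v.\label{loc2}
\end{gather}
Let $F$ be the support of the Schwartz kernel of $U$. All statements about $F$ refer to a small neighborhood of $(x_0,x_0)$. By \eqref{loc2}, we have $\varphi(x),\varphi(y)\ge0$ whenever $(x,y)\in F$ and $x\ne y$.

\begin{lemma}\label{conormal}
If $(\xi,\eta)$ is an exterior conormal of $F$ at $(x,y)$, then there is $\sigma\in\R$ with $(x,\sigma,\xi)\in\cB_2$ and $(y,\sigma,\eta)\in\cB_1$.
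\end{lemma}

\begin{proof}
For $v$ supported near $x_0$ and for small $|t|$, let $u^v(t)\in C_c^\infty(V)$ be the wave of the first medium with Cauchy data $(v,0)$. Let $W(t,x,y)$ be the kernel of $v\mapsto Uu^v(t)$ with respect to $\rho_1(y)\,dy$. By \eqref{loc1}, its columns solve the second wave equation in $(t,x)$. Since $A_1$ is symmetric, its rows solve the first wave equation in $(t,y)$. Finite propagation speed and continuity in $t$ show that $\supp W\cap\{t=0\}=F$.

Let $\psi$ have a strict maximum on $F$ at $(x,y)$, with differential $(\xi,\eta)$. Maximize $\psi-kt^2$ over $\supp W$ in a small closed ball about $(0,x,y)$. As $k\to\infty$, the maximum points converge to $(0,x,y)$. They carry exterior conormals $(\sigma_k,\xi_k,\eta_k)$ with $(\xi_k,\eta_k)\to(\xi,\eta)$. Theorem~\ref{holm} applies to each of the two equations. In particular $\sigma_k$ is bounded, and we pass to the limit along a subsequence.
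\end{proof}

\begin{lemma}\label{cone}
There is $\epsilon>0$ such that $\varphi(x),\varphi(y)\ge\epsilon|x-y|$ for $(x,y)\in F$ with $x\ne y$.
\end{lemma}

\begin{proof}
Suppose that $(x_1,y_1)\in F$, $\varrho=|x_1-y_1|>0$ and $\varphi(x_1)<\epsilon\varrho$. The closed ball of radius $\varrho/2$ about $(x_1,y_1)$ misses the diagonal, so $\varphi(x)\ge0$ on its intersection with $F$. Hence
\[
\varphi(x)+4\epsilon\varrho^{-1}|(x,y)-(x_1,y_1)|^2
\]
attains its minimum over this intersection in the interior of the ball. This gives an exterior conormal $(-\nabla\varphi(x)+O(\epsilon),O(\epsilon))$. In Lemma~\ref{conormal} we then have $\sigma=O(\epsilon)$. Since $(x_0,0,-\nu)\notin\cB_2$, this is impossible for small $\epsilon$ and near $x_0$. The argument for $\varphi(y)$ is symmetric.
\end{proof}

Lemma~\ref{conormal} permits parts of $F$ that describe the conversion of one wave mode into another. The next lemma rules them out by looking at nearly grazing waves.

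\begin{lemma}\label{tangent}
We have $|x-y|=o(\varphi(x))$ as $(x,y)\to(x_0,x_0)$ in $F$ with $x\ne y$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ consist of $0$ and all limits of $(x-y)/\varphi(y)$ as $(x,y)\to(x_0,x_0)$ in $F$ with $\varphi(y)>0$. By Lemma~\ref{cone}, the set $\mathcal K$ is compact, and $1+\nu\cdot w\ge\epsilon|w|$ for $w\in\mathcal K$. Its support function $H(\theta)=\max_{w\in\mathcal K}\theta\cdot w$ is therefore nonnegative and satisfies $H(-\nu)<1$. It suffices to prove $H=0$.

Write $a(\theta)$ for the common symbol of the two media at $x_0$. We claim that
\begin{equation}\label{match}
\Spec a(\theta)\cap\Spec a(\theta+H(\theta)\nu)\ne\emptyset\qquad\text{for all }\theta .
\end{equation}
We may assume $H=H(\theta)>0$. Choose $(x_k,y_k)\in F$ tending to $(x_0,x_0)$ such that $d_k=\varphi(y_k)>0$ and $\theta\cdot(x_k-y_k)/d_k\to H$. On the part of $F$ within distance $d_k/2$ of $(x_k,y_k)$ we have $\theta\cdot(x-y)-H\varphi(y)\le o(d_k)$. Hence
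\[
\theta\cdot(x-y)-H\varphi(y)-d_k^{-1}|(x,y)-(x_k,y_k)|^2
\]
attains its maximum there at distance $o(d_k)$ from $(x_k,y_k)$. The resulting exterior conormals tend to $(\theta,-\theta-H\nu)$, and Lemma~\ref{conormal} gives a number $\sigma$ in the limit. If $\sigma=0$, then both $\theta$ and $\theta+H\nu$ are orthogonal to $\bn$, which contradicts $\nu\cdot\bn\ne0$. So $\sigma\ne0$, and \eqref{match} follows.

Let $\be$ be a unit vector orthogonal to $\nu$ and $\bn$. For $0\ne\vartheta\perp\be$, Lemma~\ref{eig} shows that each of the three functions $t\mapsto\lambda_j(\be+t\vartheta)$ is even, real analytic, and strictly increasing for $t>0$. The function $f(t)=t+H(\be+t\nu)$ is continuous, and it is strictly increasing because $H(-\nu)<1$. Suppose that $f(0)>0$. On a small interval to the left of $0$, each $\lambda_i(\be+t\nu)$ is then strictly decreasing, and each $\lambda_j(\be+f(t)\nu)$ is strictly increasing. So \eqref{match} can hold at no more than nine points of the interval, a contradiction. Thus $H(\be)=0$. Likewise $H(-\be)=0$, and so $\mathcal K\perp\be$.

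Next let $\vartheta\perp\be$ and $\tilde\vartheta=\vartheta+H(\vartheta)\nu$, and assume that neither vector is orthogonal to $\bn$. For $t>0$ we have $H(\be+t\vartheta)=tH(\vartheta)$. By \eqref{match} and analyticity, there are $i,j$ with
\[
\lambda_i(\be+t\vartheta)=\lambda_j(\be+t\tilde\vartheta)\qquad\text{for all }t .
\]
At $t=0$ the eigenvalues $\lambda_0,\lambda_-,\lambda_+$ are $c_{66},c_{44},c_{11}$, and $c_{11}$ exceeds the other two. So $i\ne j$ would force $\{i,j\}=\{0,-\}$. Then $\lambda_-$ would be an affine function of $t^2$ along one of the two lines. By homogeneity it would be linear in the variables $(R,Z)$ of Appendix~\ref{app} on an open cone, contrary to Lemma~\ref{eig}. Hence $i=j$, and letting $t\to\infty$ gives $\lambda_j(\vartheta)=\lambda_j(\tilde\vartheta)$.

Taking $\vartheta=\pm\nu$, we find $H(\pm\nu)=0$, so that $\mathcal K\perp\nu$. Finally take $\vartheta=\vartheta_0+r\nu$ with $\vartheta_0\perp\be$ and $r$ large. Then $H(\vartheta)=H(\vartheta_0)$, and each $\lambda_j(\vartheta_0+r\nu)$ is strictly increasing for large $r$. Hence $H(\vartheta_0)=0$, and $\mathcal K=\{0\}$.
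\end{proof}

Put $\psi=\varphi+|x-x_0|^2$ and
\[
\delta(d)=\sup\{|\bc_1(x)-\bc_2(x)|:\ x\in V,\ \psi(x)\le d\}.
\]
The compact sets $\{\varphi\ge0,\ \psi\le d\}$ shrink to $x_0$ as $d\to0$, so $\delta(d)\to0$.

\begin{proposition}\label{tube}
There is $C$ such that, for all small $d>0$, we have $|x-y|\le C\delta(d)$ whenever $(x,y)\in F$ and $\psi(x)<d$.
\end{proposition}

\begin{proof}
At $x_0$, the functions $\lambda_0-\lambda_-$, $\nu\cdot\nabla\lambda_j$ and $\theta\cdot\bn$ are real analytic in $\theta\ne0$, and none of them vanishes identically. Choose a basis $\theta_1,\theta_2,\theta_3$ of vectors at which they are all nonzero, and put $\|w\|=\max_i|\theta_i\cdot w|$. The eigenvalues of $a(\theta_i)$ are then simple.

There are constants $k_0,L>0$ with the following property. If $\theta=\pm\theta_i$, $0\le k\le k_0$, and $(\theta-k\nabla\psi(x),-\theta)$ is an exterior conormal of $F$ at a point $(x,y)$ near $(x_0,x_0)$, then
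\begin{equation}\label{slope}
k\le L\big(\|x-y\|+|\bc_1(x)-\bc_2(x)|\big).
\end{equation}
Indeed, in Lemma~\ref{conormal} we have $\sigma\ne0$, since $\theta\cdot\bn\ne0$. So $a_2(x,\theta-k\nabla\psi)$ and $a_1(y,\theta)$ share an eigenvalue. By simplicity, it lies on the same branch for both. On this branch, the eigenvalue of $a_1(y,\theta)$ differs from that of $a_2(x,\theta)$ by $O(\|x-y\|+|\bc_1(x)-\bc_2(x)|)$. The eigenvalue of $a_2(x,\theta-k\nabla\psi)$ differs from that of $a_2(x,\theta)$ by at least $ck$. This proves \eqref{slope}.

By Lemmas~\ref{cone} and~\ref{tangent}, we can fix $d_0$ so small that $e^{Ld_0}\le2$, $L\delta(d_0)<k_0/8$, and
\[
\|x-y\|\le k_0\psi(x)/8\le k_0/(2L)
\]
on the compact set $F_0=F\cap\{\varphi(x)\ge0,\ \psi(x)\le d_0\}$. Let $d\le d_0/2$ and let $\epsilon'>0$ be small. Choose a smooth convex function $g$ with $g(0)=0$ and
\[
g'=L\delta(d)+\epsilon'\ \text{ on }[0,d-\epsilon'],\qquad g'=k_0/4\ \text{ on }[d,d_0].
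\]
Then $g'>L\delta$ on $[0,d_0]$, and $g(d_0)\ge k_0d_0/8$.

Suppose that $e^{-L\psi(x)}\|x-y\|-g(\psi(x))$ has a positive maximum on $F_0$. At a maximum point we have $\psi(x)<d_0$. We also have $x\neq y$, and hence $\varphi(x)>0$. Choose $\theta=\pm\theta_i$ with $\|x-y\|=\theta\cdot(x-y)$ at that point. Then $(\theta-k\nabla\psi(x),-\theta)$ is an exterior conormal of $F$, where
\[
k=L\|x-y\|+e^{L\psi(x)}g'(\psi(x))\le k_0 .
\]
Now \eqref{slope} gives $g'(\psi(x))\le L\delta(\psi(x))$, a contradiction. Thus $\|x-y\|\le2g(\psi(x))$ on $F_0$. Letting $\epsilon'\to0$ proves the proposition.
\end{proof}

\section{Recovery of the material parameters}\label{recov}

We return to the operator $U$ and the set $O$ of Section~\ref{transf}. We call $x_0$ a \emph{contact point} if there are a ball $V$ about $x_0$ and a defining function $\varphi$ of a smooth surface through $x_0$ such that:
\begin{itemize}
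\item $V_-=V\cap\{\varphi<0\}\subset O$, and $L^2(V)\subset\cH_r$ for some $r<T/2$;
\item on $V_-$, the common medium is the restriction of a smooth one;
\item on $V_+=V\cap\{\varphi>0\}$, both media are restrictions of smooth admissible ones, and the axis of the first satisfies $\bn_1\cdot\nabla\varphi\ne0$ at $x_0$.
\end{itemize}

\subsection{Recovery at an interface}

\begin{proposition}\label{jets}
Near a contact point, the restrictions of the two media to $V_+$ agree to infinite order on $\{\varphi=0\}$.
\end{proposition}

\begin{proof}
Otherwise $(\rho_2-\rho_1,\bC_2-\bC_1)=\varphi^m(\dot\rho,\dot\bC)$ on $V_+$ for some $m\ge0$, where $(\dot\rho,\dot\bC)$ is smooth and is nonzero at some point of the surface. We take this point as the origin and arrange that $\nabla\varphi(0)=\nu=(0,0,1)$.

\emph{Step 1: an integral identity.} Freeze the coefficients on each side at $0$, and fix $s>0$ and a real vector $\xi'\perp\nu$. Let $e^{i\xi'\cdot x}U_j(x^3)$ be a decaying solution of the frozen equation $(A_j+s^2)u=0$ in $x^3>0$. Extend $U_j$ to $x^3<0$ so that it is smooth there, vanishes for $x^3\le-1$, and has continuous displacement and traction at $x^3=0$. The extension solves the frozen equation with a bounded right-hand side $e^{i\xi'\cdot x}F_j(x^3)$ supported in $-1\le x^3\le0$. With $\chi\in C_c^\infty(\R^2)$ of $L^2$ norm one, put, near the origin,
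\[
\chi_h=h^{-1}\chi(x'/\sqrt h)\,e^{i\xi'\cdot x/h},\qquad f_j=\chi_hF_j(\varphi/h),
\]
and let $u_j=(h^2A_j+s^2)^{-1}f_j$ in $\tilde\Omega$.

Let $d(x)$ be the distance to the patch $\{\varphi=0,\ x'/\sqrt h\in\supp\chi\}$. By Korn's inequality, the quadratic form of $h^2A_j+s^2$ remains coercive after conjugation with $e^{cd/h}$, if $c>0$ is small. On each side of the surface, the coefficients differ from the frozen ones by $O(\sqrt h+|\varphi|)$ on $\supp\chi_h$. Also, $h\nabla$ applied to $\chi(x'/\sqrt h)$ is $O(\sqrt h)$. It follows that $u_j$ equals $\chi_hU_j(\varphi/h)$, cut off to $V$, up to an error $r_j$ with
\[
\|e^{cd/h}(r_j,h\nabla r_j)\|_{L^2}=O(\sqrt h).
\]

Since $f_j\in L^2(V_-)$, \eqref{inter} and \eqref{onO} give $(\cC_1(t)f_1,f_2)=(\cC_2(t)f_1,f_2)$ for $|t|<T/2-r$. Using
\[
(h^2A_j+s^2)^{-1}=\frac1{sh}\int_0^\infty e^{-st/h}\cC_j(t)\,dt,
\]
we obtain
\[
\int h^2(\bC_2-\bC_1)\varepsilon(u_1):\overline{\varepsilon(u_2)}+s^2(\rho_2-\rho_1)u_1\cdot\overline{u_2}\,dx=(u_1,f_2)-(f_1,u_2)=O(e^{-c/h}).
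\]
The difference of the media is $O(d(x)^m)$ in all of $\tilde\Omega$. Dividing by $h^m$ and letting $h\to0$, we get
\begin{equation}\label{moment}
\int_0^\infty(x^3)^m\,\mathcal V\,dx^3=0,\qquad\mathcal V=\dot\bC\varepsilon_1:\overline{\varepsilon_2}+s^2\dot\rho\,U_1\cdot\overline{U_2},
\end{equation}
where $\varepsilon_j=iU_j\odot\xi'+U_j'\odot\nu$.

\emph{Step 2: an invariant subspace.} In $x^3>0$, the frozen equation is the first-order system $(u',\tau')=\cN_j(u,\tau)$ for the displacement $u$ and the traction $\tau$. It is defined by
\[
\varepsilon=iu\odot\xi'+u'\odot\nu,\qquad(\bC_j\varepsilon)\nu=\tau,\qquad\tau'=s^2\rho_ju-i(\bC_j\varepsilon)\xi'.
\]
The stable subspace of $\cN_j$ is a graph $E_j=\{\tau=-\mathcal Z_ju\}$. The matrix $\mathcal Z_j$ is the surface impedance tensor, which is Hermitian by Green's formula.

Let $\dot\cN=\cN_2-\cN_1$ if $m=0$. If $m\ge1$, let $\dot\cN$ be the derivative of $\cN_1=\cN_2$ in the direction $(\dot\rho,\dot\bC)$. Write $\dot\cN(u,\tau)=(\dot u',\dot\tau')$. In both cases
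\begin{equation}\label{Bdef}
\dot u'=\bB\varepsilon:=-D^{-1}(\dot\bC\varepsilon)\nu,\qquad Dv=(\bC_2(v\odot\nu))\nu,
\end{equation}
where $\varepsilon$ is the strain associated with $(u,\tau)$ in the first medium.

We claim that $\dot\cN E_1\subset E_1$. If $m=0$, integration by parts in \eqref{moment} gives $\mathcal Z_1=\mathcal Z_2$, and the claim follows. If $m\ge1$, we apply \eqref{moment} to all translates of $U_1,U_2$ in $x^3$ and differentiate $m+1$ times. This gives $\mathcal V=0$ pointwise. The variation of the stress is $\dot S=\dot\bC\varepsilon_1+\bC_1(\dot u'\odot\nu)$, and $\dot S\nu=0$. Pairing $\dot S$ with $\overline{\varepsilon_2}$, we find
\[
\dot\tau_1'\cdot\overline{U_2}-\dot u_1'\cdot\overline{\tau_2}=\mathcal V=0 .
\]
Since $\mathcal Z_1$ is Hermitian and $U_2(0)$ is arbitrary, $\dot\tau_1'=-\mathcal Z_1\dot u_1'$. This proves the claim.

\emph{Step 3: isolating the qP wave.} Put $\lambda=-s^2$. The eigenvalues of $\cN_1$ are the numbers $i\zeta$ for which $\det(a_1(\xi'+\zeta\nu)-\lambda)=0$. For $\lambda\in\mathbb C\setminus[0,\infty)$ no root $\zeta$ is real. So $E_1$ is holomorphic in $\lambda$ there, and it remains invariant under $\dot\cN$.

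Let $\xi'\ne0$ and $\lambda_*=\min_{\zeta\in\R}\lambda_+(\xi'+\zeta\nu)$. Recall that $\lambda_0,\lambda_-<\lambda_+$. At $\lambda=\lambda_*$, the quartic $Q$ of Appendix~\ref{app} has a multiple real root on the qP sheet and at least two real roots on the qSV sheet. Hence the former is double and the latter are simple. For $\lambda$ slightly below $\lambda_*$ there are thus two nonreal qP roots, two real qSV roots and two real SH roots. As $Q$ and $\lambda_0-\lambda$ are coprime, these six roots are distinct on a nonempty open set of such $(\xi',\lambda)$.

For each real root, $d\zeta/d\lambda$ is real and nonzero. So its eigenline belongs to exactly one of the two limits $E_1(\lambda\pm i0)$. The intersection of these limits is therefore the eigenline of the decaying qP root, and this line is invariant under $\dot\cN$. By \eqref{Bdef}, this gives
\[
\bB(v\odot\xi)\times v=0,\qquad\xi=\xi'+\zeta\nu,\quad v=v(\xi,\lambda),
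\]
where $v(\xi,\lambda)$ is the polarization \eqref{pol}. This is a polynomial identity in $(\xi,\lambda)$. By analyticity in $(\xi',\lambda)$, it holds on an open subset of the complex hypersurface $\{Q=0\}$. Since $Q$ is irreducible, it holds on the whole hypersurface. Lemma~\ref{comm} now yields $\bB=0$.

Thus $(\dot\bC\varepsilon)\nu=0$ for all $\varepsilon$, and $\dot u'=0$. Since $E_1$ is a graph over $u$ for $s>0$, we also get
\[
0=\dot\tau'=s^2\dot\rho\,u+(\dot\bC(u\odot\xi'))\xi'\qquad\text{for all }u,\xi',s .
\]
So $\dot\rho=0$, and $(\dot\bC(u\odot\xi))\xi=0$ for all $u$ and $\xi$. A tensor with the elastic symmetries is determined by its acoustic tensor. Hence $\dot\bC=0$ at the origin, a contradiction.
\end{proof}

\subsection{Recovery in the interior}

\begin{proposition}\label{local}
In the local setting of Section~\ref{kernel}, there is a neighborhood $V'$ of $x_0$ in which the two media agree and $(Uv)|_{V'}=v$ for all $v\in L^2(V')$.
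\end{proposition}

\begin{proof}
Fix a cutoff $\chi$ with small support, equal to $1$ near $x_0$, and put $U_0u=U(\chi u)$ for smooth $u$. By Lemma~\ref{cone} and \eqref{loc1}, we have $A_2U_0u=U_0A_1u$ in a fixed neighborhood of $x_0$. Iterating this identity and using ellipticity, we see that $U_0u$ is smooth there.

If $u$ is an infinitesimal rigid motion, then $A_1u=A_2u=0$. So $U_0u-u$ is a time-independent solution for the second medium that vanishes in $V_-$. By Theorem~\ref{holm}, it vanishes near $x_0$. Consequently there is a smooth field $\bB(x)$ of linear maps from symmetric matrices to vectors such that
\[
\cR u:=U_0u-u-\bB\varepsilon(u)
\]
vanishes near $x_0$ for every affine $u$. Both $\bB$ and $\cR u$ vanish in $V_-$, for every smooth $u$.

Let $G=\{\psi<d\}$, let $\delta(d)<\delta<1$, and let $u$ be a fixed smooth function. The constants below are independent of $d$ and $\delta$. Let $I$ be a cube of side $\delta$. By Proposition~\ref{tube}, the restriction of $U_0u$ to $I\cap G$ depends only on $u$ in a concentric cube of side $C\delta$. We apply the $L^2$ bound for $U$ to linear functions that vanish at the center of $I$, and then to the first-order Taylor remainder of $u$ at this center. This gives
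\[
\|\bB\|_{L^2(I\cap G)}\le C\delta|I|^{1/2},\qquad\|\cR u\|_{L^2(I\cap G)}\le C\delta^2|I|^{1/2}.
\]
Summing over the cubes that meet $G\setminus V_-$, we get $\|\bB\|_{L^2(G)}\le C\delta$ and $\|\cR u\|_{L^2(G)}\le C\delta^2$.

In coordinates with $\psi$ as third coordinate, $G$ is a half-space, and $\bB$ and $\cR u$ are fixed smooth functions supported in a small subset of its closure. Interpolation with high Sobolev norms therefore gives, with $\kappa=9/10$,
\[
\|\bB\|_{C^0(G)}\le C\delta^\kappa,\qquad\|\cR u\|_{C^2(G)}\le C\delta^{2\kappa}.
\]

The intertwining relation reads
\[
\mathcal Lu:=(A_2-A_1)u+A_2(\bB\varepsilon(u))-\bB\varepsilon(A_1u)=\cR A_1u-A_2\cR u .
\]
Here $\mathcal L$ is a differential operator of order three. Letting $u$ run through a basis of the polynomials of degree at most three, we find that all its coefficients are $O(\delta^{2\kappa})$ in $G$. Up to a constant factor, its principal symbol is
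\[
a_2b-ba_1=[a_1,b]+(a_2-a_1)b,\qquad b(\xi)v=\bB(v\odot\xi).
\]
The last term is $O(\delta^{1+\kappa})$, so $[a_1,b]=O(\delta^{2\kappa})$. By Lemma~\ref{comm}, the linear map $\bB\mapsto[a_1,b]$ is injective, and it is uniformly so near $x_0$. Hence $\bB=O(\delta^{2\kappa})$ in $G$. A second interpolation gives $\|\bB\|_{C^2(G)}\le C\delta^{2\kappa^2}$.

It follows that all coefficients of $A_2-A_1$ are $O(\delta^{3/2})$ in $G$. The principal ones determine $\bc_2-\bc_1$. Letting $\delta\downarrow\delta(d)$, we obtain
\[
\delta(d)\le C\delta(d)^{3/2}.
\]
Since $\delta(d)\to0$, we conclude that $\delta(d)=0$ for small $d$. We may now let $\delta\to0$ in the estimates above. This gives $A_1=A_2$ and $U_0u=u$ in $G$. Finally,
\[
A_ju=-\dv(\bc_j\varepsilon(u))-(\bc_j\varepsilon(u))\nabla\log\rho_j ,
\]
so $\rho_1/\rho_2$ is constant near $x_0$. It equals $1$ in $V_-$.
\end{proof}

\begin{proposition}\label{contact}
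Every contact point belongs to $O$.
\end{proposition}

\begin{proof}
Extend the first medium from $V_+$ to $V_-$ as a smooth admissible medium, and use the same extension for the second. By Proposition~\ref{jets} and Lemma~\ref{eig}(iii), both new media are smooth and admissible, after shrinking $V$. Denote their operators by $\tilde A_j$. We check that they form a local setting, together with the compression of $U$ to $L^2(V)$. Condition \eqref{loc2} follows from \eqref{onO}, so only \eqref{loc1} needs proof.

Let $v\in C_c^\infty(V)$. Modify $v$ in $V_-$ to obtain a piecewise smooth function $v'$, compactly supported in $V$, whose displacement and traction are continuous across the surface for the original media. Then $v'$ lies in the domains of $A_1$ and $A_2$. Differentiating \eqref{inter} twice at $t=0$ gives $A_2Uv'=UA_1v'$. By \eqref{onO}, the function
\[
g=Uv-v=Uv'-v'
\]
lies in $H^1$ and vanishes in $V_-$. Therefore $\tilde A_2g=A_2g=(UA_1-A_2)v'$ in $V$. By \eqref{onO} again, the right-hand side equals $(U\tilde A_1-\tilde A_2)v$ in $V_+$, and both expressions vanish in $V_-$. Hence $\tilde A_2Uv=U\tilde A_1v$ in $V$.

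Proposition~\ref{local} now shows that the original media agree in a neighborhood $V'$ of $x_0$, and that $(Uv)|_{V'}=v$ for $v\in L^2(V')$. As $U$ is a contraction, $Uv=v$ in all of $\tilde\Omega$.
\end{proof}

We come to the main result.

\begin{theorem}\label{main}
Let $(\rho_j,\bC_j)$, $j=1,2$, be piecewise smooth admissible transversely isotropic media in $\Omega$, with interface sets $\Gamma_j$. Suppose that they have the same map $\Lambda_T^\Sigma$. Then
\[
\rho_1=\rho_2,\qquad\bC_1=\bC_2,\qquad\bn_1=\pm\bn_2\qquad\text{in }\Omega(T)\setminus\Gamma_2,
\]
where $\Omega(T)$ is defined by the first medium.
\end{theorem}

\begin{proof}
Take an axis path ending at a given point of $\Omega(T)$, and prolong it slightly. The neighboring axis paths $\gamma_q$ are parametrized by their initial points $q\in\Sigma$. They have travel times less than some $r<T/2$, and they cover a neighborhood of the given point. Their crossing points with $\Gamma_1$ depend on $q$ through local diffeomorphisms. By Proposition~\ref{control}, every point of such a path has a neighborhood $V$ with $L^2(V)\subset\cH_r$.

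We call $q$ regular if the following conditions hold:
\begin{enumerate}
\item[(a)] $\gamma_q$ avoids $\Gamma_2'$;
\item[(b)] near each point of $\gamma_q\cap\Gamma_1$, the set $\Gamma_2$ is either empty or equal to $\Gamma_1$;
\item[(c)] elsewhere $\gamma_q$ meets $\Gamma_2$ transversally.
\end{enumerate}
Condition (a) fails only on a closed null set. Given (a), condition (b) fails only if a crossing point lies on the relative boundary of $\Gamma_1\cap\Gamma_2$ in $\Gamma_1$, which is closed and nowhere dense. Given (a) and (b), condition (c) fails only on a null set, by Sard's theorem. So the regular points are dense. A regular path meets $\Gamma_1\cup\Gamma_2$ in finitely many points. Near each of them this set is a single smooth surface transversal to the path.

We show that a regular path lies in $O$. Its initial point is a contact point, because $D_0\subset O$, and so it belongs to $O$.

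Consider a segment that avoids $\Gamma_1\cup\Gamma_2$ and starts in $O$. We use the coordinates of the proof of Proposition~\ref{control}, on a box $|x'|\le\epsilon$, $0\le x^3\le b'$ whose bottom lies in $O$. If the endpoint of the segment were not in $O$, the function $x^3+b'|x'|^2/\epsilon^2$ would attain its minimum over the complement of $O$ in the interior of the box. Its level surfaces are transversal to $\bn_1$, so the minimum point would be a contact point. This contradicts Proposition~\ref{contact}.

At a crossing point, the same argument applied to the neighboring axis lines shows that the near side lies in $O$. The crossing point is then a contact point, and so it lies in $O$ as well. By induction, the whole path lies in $O$.

Thus $O$ is dense in $\Omega(T)$. Both media are continuous in the open set $\Omega(T)\setminus\Gamma_2$, so they agree there. The stiffness tensor determines the axis by Lemma~\ref{eig}(iii).
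\end{proof}

\begin{corollary}\label{global}
In Theorem~\ref{main}, let $\Sigma=\partial\Omega$. Suppose that there is $\phi\in C^\infty(\R^3)$ such that the first medium is smooth up to the boundary in each of finitely many layers $\Omega\cap\{t_k<\phi<t_{k+1}\}$ that fill $\Omega$, and that $\sqrt{c_{44}}\,|\bn\cdot\nabla\phi|\ge1$ for this medium. If $T>2(\max_{\overline\Omega}\phi-\min_{\overline\Omega}\phi)$, then the two media agree almost everywhere in $\Omega$.
\end{corollary}

\begin{proof}
From a point of $\Omega$, follow the axis in the direction of decreasing $\phi$. The curve crosses the layer boundaries transversally and reaches $\partial\Omega$ within travel time $\max\phi-\min\phi$. For almost every starting point it avoids $\Gamma_1'$, and by Sard's theorem it meets $\partial\Omega$ transversally. So $\Omega(T)$ has full measure in $\Omega$.
\end{proof}

\begin{rem}\label{sharp}
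The time in Theorem~\ref{main} is optimal. Let $\Sigma$ lie in a flat part $\{x^3=0\}$ of the boundary, and let $\Omega$ be so large that no wave from $\Sigma$ reaches the nonflat part before time $T$. Let the medium be smooth and depend only on $x^3$, with vertical axis. Then $\partial_1u_1+\partial_2u_2$ and $u_3$ satisfy a closed system that does not involve $c_{66}$. The function $g=\partial_1u_2-\partial_2u_1$ satisfies
\[
\rho\,\partial_t^2g=\rho c_{66}(\partial_1^2+\partial_2^2)g+\partial_3(\rho c_{44}\partial_3g),
\]
whose signals move vertically with speed at most $\sqrt{c_{44}}$. These three functions determine $u$ on each horizontal plane. Hence $\Lambda_T^\Sigma$ does not change if $c_{66}$ is altered, as a function of $x^3$, below the depth where the vertical travel time equals $T/2$.
\end{rem}

\appendix
\section{Calculations with the transversely isotropic symbol}\label{app}

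\subsection{The eigenvalues}

We fix admissible parameters. Write $\xi=\xi_\perp+z\bn$ with $\xi_\perp\perp\bn$, and put $R=\xi_\perp\cdot\xi_\perp$ and $Z=z^2$. The vector $\bn\times\xi$ is an eigenvector of $a(\xi)$ with eigenvalue $\lambda_0=c_{66}R+c_{44}Z$. Moreover,
\begin{equation}\label{block}
a\,\xi_\perp=(c_{11}R+c_{44}Z)\xi_\perp+c_*zR\,\bn,\qquad a\,\bn=c_*z\,\xi_\perp+(c_{44}R+c_{33}Z)\bn .
\end{equation}
The other two eigenvalues are thus the roots of
\[
Q(\xi,\lambda)=(c_{11}R+c_{44}Z-\lambda)(c_{44}R+c_{33}Z-\lambda)-c_*^2RZ .
\]
They are given by
\[
2\lambda_\pm=(c_{11}+c_{44})R+(c_{33}+c_{44})Z\pm\sqrt{\mathsf D},\qquad\mathsf D=\big((c_{11}-c_{44})R-(c_{33}-c_{44})Z\big)^2+4c_*^2RZ .
\]
On $\{Q=0\}$, the vector
\begin{equation}\label{pol}
v(\xi,\lambda)=c_*z\,\xi_\perp+(\lambda-c_{11}R-c_{44}Z)\bn
\end{equation}
satisfies $a(\xi)v=\lambda v$.

\begin{lemma}\label{eig}
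\emph{(i)} On the quadrant $R,Z\ge0$, $(R,Z)\ne0$, the three eigenvalues are real analytic and have positive partial derivatives. Moreover $c_{44}Z\le\lambda_0,\lambda_-<\lambda_+$.

\emph{(ii)} The function $\lambda_-$ is not linear in $(R,Z)$ on any open cone, and $Q$ is irreducible in $\mathbb C[\xi,\lambda]$.

\emph{(iii)} The map from the admissible parameters $(\rho,\pm\bn,c_{ij})$ to $(\rho,\bC)$ is an injective immersion.
\end{lemma}

\begin{proof}
(i) By \eqref{adm1} we have $c_{11},c_{33}>c_{44}$, and $\mathsf D>0$ on the quadrant. The square root of a positive binary quadratic form is either convex or concave, and it is homogeneous of degree one. So the partial derivatives of $\lambda_\pm$ are monotone in $Z/R$, and it suffices to compute them on the edges. At $Z=0$,
\[
\nabla\lambda_+=\Big(c_{11},\ c_{44}+\frac{c_*^2}{c_{11}-c_{44}}\Big),\qquad\nabla\lambda_-=\Big(c_{44},\ c_{33}-\frac{c_*^2}{c_{11}-c_{44}}\Big).
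\]
The formulas at $R=0$ follow by exchanging $R$ with $Z$ and $c_{11}$ with $c_{33}$. All entries are positive by \eqref{adm1}. In particular $\lambda_-\ge\lambda_-|_{R=0}=c_{44}Z$. Finally, $\lambda_+$ is at least as large as both diagonal entries in \eqref{block}, and $c_{11}>c_{66}$ by the positivity of $\bC$. Hence $\lambda_0<\lambda_+$.

(ii) The form $\mathsf D$ is the square of a linear form in $(R,Z)$ only if $c_*^2$ equals $0$ or $(c_{11}-c_{44})(c_{33}-c_{44})$. Both cases are excluded. So $\mathsf D$ is a multiple of $(R+\beta_1Z)(R+\beta_2Z)$ with distinct nonzero $\beta_1,\beta_2$. The two factors are distinct irreducible polynomials in $\xi$. Thus the discriminant of $Q$ with respect to $\lambda$ is not a square.

(iii) By (ii), $\bC$ is not isotropic. So the infinitesimal rotations that preserve $\bC$ are exactly those about $\bn$, and $\bC$ determines $\pm\bn$. An infinitesimal tilt of the axis changes $\bC$ by a nonzero tensor that is odd under the half-turn about $\bn$. A change of the moduli is even under this half-turn. Hence the differential is injective.
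\end{proof}

\subsection{Multiple roots}

\begin{lemma}\label{roots}
Let $N=(\sigma,\theta)$ lie outside $\cB$. If $\sigma=0$, the implication in \eqref{simple} holds for all small $|\omega|$. If $\sigma\ne0$, it holds for all large $|\omega|$.
\end{lemma}

\begin{proof}
We have $p_j(N)\ne0$, and we must show that $i$ is not a multiple root of $\tau\mapsto p_j(\Xi+\tau N)$. This is clear for the real quadratic $p_1$. It is also clear if $\Xi$ is parallel to $N$. We therefore consider $p_2=Q(\xi,\omega^2)$, with $\Xi$ and $N$ independent. Put $\theta_n=\theta\cdot\bn$.

\emph{The case $\sigma=0$.} Here $\theta_n\ne0$. By compactness it suffices to take $\omega=0$. Then $Q=c_{11}c_{44}(R+\alpha_1Z)(R+\alpha_2Z)$. The discriminant of this quadratic form is
\[
\big((\sqrt{c_{11}c_{33}}-c_{44})^2-c_*^2\big)\big((\sqrt{c_{11}c_{33}}+c_{44})^2-c_*^2\big),
\]
which is nonzero by \eqref{adm1} and \eqref{adm2}. So $\alpha_1\ne\alpha_2$. A common zero of the two factors has $z=0$, whereas $\operatorname{Im}z=\theta_n\ne0$ at $\tau=i$.

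Suppose that one factor equals $k(\tau-i)^2$ along the line, with $k\ne0$. Let $\tau_0$ be the real zero of $z(\tau)$. Then $R(\tau_0)=k(\tau_0-i)^2$ and $R'(\tau_0)=2k(\tau_0-i)$. These two numbers are real, but their quotient is not, a contradiction.

\emph{The case $\sigma\ne0$.} Write $Q=c_{11}c_{44}[(R-\ell)^2-\Delta]$, where $\ell$ is a linear and $\Delta$ a quadratic form in $(z^2,\omega^2)$. Setting $z=0$ shows that $\Delta\not\equiv0$. Suppose that $i$ is a multiple root. Since the polynomial is real, $p_2=p_2(N)q^2$ on the plane spanned by $\Xi$ and $N$. Here $q$ is the quadratic form for which $\Xi,N$ is an orthonormal basis.

Assume first that $(\omega,\xi\cdot\bn)$ and $(\sigma,\theta_n)$ are independent. Then $(\omega,z)$ are coordinates on the plane, and in these coordinates
\[
(R-\ell-kq)(R-\ell+kq)=\Delta,\qquad k^2=p_2(N)/(c_{11}c_{44})\ne0 .
\]
The values of the two factors at $N$ do not depend on $\Xi$, and they are not both zero. The binary quartic $\Delta$ has only finitely many quadratic divisors with a prescribed nonzero value at $(\sigma,\theta_n)$. So there are finitely many possibilities for the pair of factors, and hence for $q$. Each $q$ determines the coordinates of $\Xi$ up to sign. Thus only finitely many values of $\omega$ occur.

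In the remaining case, $\Xi=cN+(0,\xi')$ with $c\in\R$ and $0\ne\xi'\perp\bn$. The nonreal number $\epsilon=1/(c+i)$ is then a multiple root of
\[
(R(\epsilon)-\ell_0)^2-\Delta_0,\qquad R(\epsilon)=(\theta_\perp+\epsilon\xi')\cdot(\theta_\perp+\epsilon\xi'),
\]
where $\ell_0,\Delta_0$ are the values of $\ell,\Delta$ at $N$. The derivative $R'$ has no nonreal zero. So $R(\epsilon)=\ell_0$ and $\Delta_0=0$. If $\ell_0\ge0$, then $Q=\partial_RQ=0$ at $(R,Z,\lambda)=(\ell_0,\theta_n^2,\sigma^2)$. This is impossible, because $Q=(\lambda_+-\lambda)(\lambda_--\lambda)$ with $\lambda_-<\lambda_+$ and $\partial_R\lambda_\pm>0$. Hence $\ell_0<0$. Multiplying $R(\epsilon)=\ell_0$ by $(c+i)^2$ and taking real parts, we get
\[
|\xi_\perp|^2-|\theta_\perp|^2=-|\ell_0|(c^2-1).
\]
So $c$ is bounded in terms of $N$, and so is $\omega=c\sigma$.
\end{proof}

\subsection{First-order symbols that preserve the polarizations}

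\begin{lemma}\label{comm}
Let $\bB$ be a linear map from symmetric matrices to vectors, and put $b(\xi)v=\bB(v\odot\xi)$. Suppose that $b(\xi)v\times v=0$ for both vectors $v=v(\xi,\lambda_\pm(\xi))$ and all real $\xi$. Then $\bB=0$. The hypothesis holds in particular if $[a(\xi),b(\xi)]=0$ for all $\xi$.
\end{lemma}

\begin{proof}
The last statement follows because the eigenvalues of $a(\xi)$ are simple for a dense set of $\xi$.

For $Rz\ne0$, the two polarizations span the plane of $\xi_\perp$ and $\bn$. So $b(\xi)$ preserves this plane and commutes with $a(\xi)$ on it. The vector $b(\xi)\bn$ depends linearly on $\xi$, and its component orthogonal to $\bn$ is parallel to $\xi_\perp$. Hence
\[
b(\xi)\bn=\beta\,\xi_\perp+\ell(\xi)\bn
\]
for a constant $\beta$ and a linear form $\ell$. On the plane, $b(\xi)$ is a linear combination of the identity and $a(\xi)$. By \eqref{block},
\[
b(\xi)\xi_\perp=\Big(\ell(\xi)+\beta\,\frac{(c_{11}-c_{44})R-(c_{33}-c_{44})Z}{c_*z}\Big)\xi_\perp+\beta R\,\bn .
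\]
Letting $z\to0$ shows that $\beta=0$. Thus
\[
\bB(\bn\odot\xi)=\ell(\xi)\bn,\qquad\bB(\xi_\perp\odot\xi)=\ell(\xi)\xi_\perp .
\]
The first identity gives $\bB(\bn\odot\xi_\perp)=\ell(\xi_\perp)\bn$. The coefficient of $z$ in the second gives $\bB(\bn\odot\xi_\perp)=\ell(\bn)\xi_\perp$. So $\ell=0$. The matrices $\bn\odot\xi$ and $\xi_\perp\odot\xi_\perp$ span all symmetric matrices, and therefore $\bB=0$.
\end{proof}

\end{document}
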